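# Tverberg numbers are polynomial, but not linear, in the Radon number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weak Eckhoff conjecture asserts that every convexity space with Radon number $r$ has Tverberg numbers $r_k=O(rk)$. We disprove it: the geodesic convexity of a Cartesian product of cliques and a path can have $r_k=\Omega(r^2k)$. We prove the matching bound $r_k=O(r^2k)$ for all spaces satisfying the separation axiom $S_3$. For arbitrary convexity spaces we prove $r_k=O(r^4\log r\cdot k)$; the previous coefficient of $k$ was about $r^{r^{r^{\log r}}}$. More precisely, $r_k=O(h^3\log h\cdot rk)$, where $h$ is the Helly number, so the conjecture does hold for bounded $h$. The main tools are a nearly optimal colorful Helly theorem and a dimension-free Gaussian minimax inequality.

## 1. Introduction

A *convexity space* is a nonempty set $X$ with a family of subsets, called *convex*, that contains $\varnothing$ and $X$ and is closed under intersections. We write $\operatorname{conv}A$ for the smallest convex set containing $A$.

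The *Tverberg number* $r_k$ is the least $N$ such that any $N$ points can be partitioned into $k$ parts whose hulls have a common point. The *Radon number* is $r=r_2$. We allow repeated points. This does not change $r_2$ and only strengthens the upper bounds; our lower bound uses distinct points.

The *Helly number* is the least $h$ such that every finite family of convex sets with empty intersection has a subfamily of at most $h$ sets with empty intersection. Levi [16] proved $h<r$.

A *halfspace* is a convex set with convex complement. A space is $S_3$ if every convex set can be separated from every point outside it by complementary halfspaces. It is $S_4$ if any two disjoint convex sets can be so separated. Chepoi [8] develops the theory of $S_3$ for geodesic convexity in graphs. Our counterexamples belong to his class of meshed $S_3$-graphs.

### Previous results

Tverberg's theorem says that $r_k=(r-1)(k-1)+1$ in $\mathbb R^d$. Calder and Eckhoff asked whether this is an upper bound in every convexity space (see [10]). Bukh [7] gave a counterexample with $r=4$ and $r_k\ge 3k-1$, one more than the conjectured value. This left the following problem, called a central open problem of abstract convexity in [15]; see also [4, 9, 18].

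> **Weak Eckhoff conjecture.** There is an absolute constant $C$ such that $r_k\le Crk$ in every convexity space.

The known upper bounds were as follows.

| Class | Bound on $r_k$ | Source |
|---|---|---|
| all spaces | $r^{\lceil\log_2k\rceil}$ | Jamison [14] |
| all spaces | $c(r)\,k^2\log^2k$ | Bukh [7] |
| all spaces | about $r^{r^{r^{\log r}}}k$ | Pálvölgyi [18] |
| $S_4$ | $O(rk^2\log k)$ | Alon–Smorodinsky [3] |
| $S_4$, $k>r$ | $O(r^2k\log k)$ | Keller–Smorodinsky [15] |
| $S_3$ | $O(h\log h\cdot rk)$, hence $O(r^2\log r\cdot k)$ | Cho–Holmsen–Jung–Liu [9] |

### New results

All implied constants below are absolute.

**Theorem 1.** For all integers $q\ge2$ and $\ell\ge1$ there is a graph whose geodesic convexity is $S_3$ and $S_4$, has Helly number $q$ and Radon number $O(q+\ell)$, and satisfies
$$r_k>\tfrac14\,q\ell k\qquad\text{for all }k\ge 2q^2\ell\,4^{\ell}.$$

Taking $\ell=q$ gives $r_k=\Omega(r^2k)$ with $r$ arbitrarily large. **Thus the weak Eckhoff conjecture is false.**

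For the upper bounds, an *$s$-sample* from a probability measure $\mu$ means a sequence of $s$ independent points with law $\mu$. A space has property $\mathrm{Sel}(s)$ if, for every finitely supported $\mu$, some point lies in the hull of an $s$-sample with probability at least $1/2$.

**Theorem 2.** Let $2\le h\le r$. Every convexity space with Radon number at most $r$ and Helly number at most $h$ has $\mathrm{Sel}(s)$ for some $s=O(h^3\log h\cdot r)$. Consequently
$$r_k=O(h^3\log h\cdot rk).$$
In particular, every convexity space satisfies $r_k=O(r^4\log r\cdot k)$.

So the conjecture holds for bounded Helly number, with no separation axiom. Theorem 1 with $\ell\ge q$ shows that a factor of order at least $h$ is necessary.

**Theorem 3.** Every $S_3$ space with Radon number at most $r$ has $\mathrm{Sel}(s)$ for some $s=O(r^2)$. Consequently $r_k=O(r^2k)$.

By Theorems 1 and 3, the supremum of $r_k/k$ over all $k$ and all $S_3$ spaces with Radon number at most $r$ is $\Theta(r^2)$. The same is true for $S_3$-graphs.

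The Tverberg bounds follow from $\mathrm{Sel}(s)$ by a standard lemma, which uses the random equipartition of [9] and the greedy argument of [1].

**Lemma 4.** $\mathrm{Sel}(s)$ implies $r_k\le 2sk$. It also implies that, for every finitely supported probability measure $\mu$ and $0<\varepsilon\le1$, some set of at most $2\varepsilon^{-s}$ points meets every convex set of measure at least $\varepsilon$.

*Proof.* Given $2sk$ points, apply $\mathrm{Sel}(s)$ to their empirical measure, obtaining a point $x$. A set of $s$ independent uniform indices can be randomly enlarged to a uniform $s$-element index set. So a uniform $s$-element subset has $x$ in its hull with probability at least $1/2$. Hence some partition into $2k$ blocks of size $s$ has $k$ blocks with $x$ in their hulls. Add the remaining points to one of these blocks.

For the second claim, start with $N=\varnothing$. While some convex $K$ with $\mu(K)\ge\varepsilon$ misses $N$, add to $N$ the point given by $\mathrm{Sel}(s)$ for $\mu(\cdot\mid K)$. Each step raises by at least $\varepsilon^s/2$ the probability that the hull of an $s$-sample from $\mu$ meets $N$. ∎

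Thus every convexity space has weak $\varepsilon$-nets of size $2\varepsilon^{-O(r^4\log r)}$. The previous general exponent, from Holmsen and Lee [12], was superexponential in $r$. For $S_3$ spaces we get exponent $O(r^2)$, improving $O(r^2\log r)$ from [9].

## 2. The counterexample

*Proof of Theorem 1.* Put
$$t=q\ell,\qquad b=q4^\ell,\qquad n=t^2b,\qquad d=nb+1.$$
Take the Cartesian product of $d$ copies of the clique $K_q$ and the infinite path on $\mathbb N$. Its geodesically convex sets are the boxes $A_1\times\dots\times A_d\times J$, where $A_j\subseteq[q]$ and $J$ is an interval.

A family of boxes has empty intersection exactly when it does so in some coordinate. It follows that the Helly number is $q$ and that the space is $S_4$. Points are convex, so it is also $S_3$.

**The Radon number.** Take $R=q+\lceil\log_2d\rceil+2$ points. We count the nonempty proper sets $I\subset[R]$ for which the points indexed by $I$ and by its complement have disjoint hulls. Some coordinate must witness this disjointness. A clique coordinate witnesses at most $2^q$ sets $I$, since $I$ must be the preimage of a subset of $[q]$. The path coordinate witnesses at most $2(R-1)$. Since
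$$d2^q+2(R-1)<2^R-2,$$
a Radon partition exists. So $r\le R=O(q+\ell)$.

**A random configuration.** We claim that there are $z_1,\dots,z_n\in[q]^d$ with the following property:

$(*)$ For any $b$ pairwise disjoint subsets of $[n]$, each of size at most $t$, the corresponding $b$ hulls in $[q]^d$ have no common point.

Choose all coordinates of all $z_i$ independently and uniformly, and fix $b$ such subsets. In a given coordinate, each subset misses a given symbol with probability at least $(1-1/q)^t\ge4^{-\ell}$, independently of the other subsets. So the probability that some symbol occurs in all $b$ subsets is at most
$$q\exp(-b4^{-\ell})=qe^{-q}\le\tfrac12 .$$
The hulls have a common point only if this happens in all $d$ coordinates, which has probability at most $2^{-d}$. There are at most $2^{nb}<2^d$ choices of subsets. This proves the claim.

**No Tverberg partition.** Let $k\ge2tb$ and $N=\lfloor k/(2tb)\rfloor$. Take $N$ copies of each $z_i$, say that they have *type* $i$, and give all $nN$ copies distinct path coordinates. Suppose these points have a partition into $k$ parts whose hulls share a point. Call a part *small* if it has at most $t$ points.

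Choose a maximal collection of small parts with pairwise disjoint sets of types. By $(*)$ it has fewer than $b$ members, so it uses fewer than $tb$ types. Every small part contains a point of one of these types. Hence there are fewer than $tbN$ small parts.

There are at most $nN/t=tbN$ other parts. So $k<2tbN\le k$, a contradiction. Therefore
$$r_k>nN\ge t^2b\cdot\frac{k}{4tb}=\frac{q\ell k}{4}.\qquad\blacksquare$$

## 3. A colorful Helly theorem and a sampling lemma

From now on the space has Radon number at most $r$ and Helly number at most $h$, where $2\le h\le r$. By Levi's inequality, $h=r$ is always allowed. Put
$$m=2^{r-1}h\lceil\log_2h\rceil .$$
Then $m\ge h$ and $2ehm\le e\,2^rr^3\le e^{3r}$.

**Theorem 5.** Let $\mathcal F_1,\dots,\mathcal F_m$ be finite families of convex sets, each with empty intersection. Then there are $K_i\in\mathcal F_i$ with $K_1\cap\dots\cap K_m=\varnothing$.

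Holmsen and Lee [12] proved this with about $r^{r^{\log r}}$ families. We combine their idea of indexing obstructions by partitions with a doubling argument.

*Proof.* Regard the members of $\mathcal F_i$ as objects of color $i$. A *$t$-selection on* $S\subseteq[m]$ is a set of objects with colors in $S$ and at most $t$ objects of each color. Say that it *intersects* if its members have a common point.

We claim that if all $t$-selections on $S$ intersect, then after deleting fewer than $2^{r-1}h$ colors from $S$, all $2t$-selections intersect.

Choose a maximal collection of non-intersecting $2t$-selections on $S$, each of size at most $h$, with pairwise disjoint color sets. Suppose it has at least $2^{r-1}-1$ members. Assign a different member to each unordered partition $\{I,J\}$ of $[r]$ into two nonempty sets. Split that member into two $t$-selections $\tau_I$ and $\tau_J$.

For each $i\in[r]$, the union $\bigcup_{I\ni i}\tau_I$ takes one half of each assigned member. Since the color sets are disjoint, it is a $t$-selection, so its members have a common point $x_i$. For every partition $\{I,J\}$ we then have
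$$\operatorname{conv}\{x_i:i\in I\}\cap\operatorname{conv}\{x_j:j\in J\}\subseteq\bigcap\tau_I\cap\bigcap\tau_J=\varnothing .$$
This contradicts the bound on the Radon number.

So the collection uses fewer than $2^{r-1}h$ colors. Delete them. By maximality and the Helly property, all $2t$-selections on the remaining colors intersect. This proves the claim.

If the theorem fails, then all $1$-selections on $[m]$ intersect. Apply the claim $\lceil\log_2h\rceil$ times. Some color $i$ survives, and any $h$ members of $\mathcal F_i$ intersect. Then $\bigcap\mathcal F_i\ne\varnothing$, a contradiction. ∎

**Remark.** The exponential factor is necessary. The cube $\{0,1\}^d$ with $d=2^{r-1}-2$ has Radon number at most $r$, because each coordinate separates at most one unordered bipartition. Its $d$ pairs of opposite facets show that more than $d$ families are needed. By Holmsen's theorem [11], applied as in [12], Theorem 5 also bounds the fractional Helly number by $m=2^{r+O(\log r)}$. A single-exponential bound was previously known for $S_3$ spaces [13].

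Now let $(\Omega,\nu)$ be a finite probability space, and attach to each $\omega\in\Omega$ a finite family $\mathcal F(\omega)$ of convex sets. Call $(\omega_1,\dots,\omega_h)$ *obstructed* if there are $K_j\in\mathcal F(\omega_j)$ with $\bigcap_jK_j=\varnothing$.

**Lemma 6.** Suppose that $\nu\{\omega:x\in\bigcap\mathcal F(\omega)\}<1/2$ for every $x\in X$. Then:

(a) There are independent random sets $U_1,\dots,U_h\subseteq\Omega$ with $\Pr(\omega\in U_j)\le2hm\,\nu(\omega)$ for all $\omega$ and $j$, such that $U_1\times\dots\times U_h$ contains an obstructed tuple with probability at least $e^{-h}$.

(b) A tuple of $h$ independent elements with law $\nu$ is obstructed with probability at least $e^{-3hr}$.

*Proof.* Call $\tau\subseteq\Omega$ *bad* if $|\tau|\le h$ and the family $\bigcup_{\omega\in\tau}\mathcal F(\omega)$ has empty intersection. Choose weights $w_\tau\ge0$ on the bad sets to maximize $W=\sum_\tau w_\tau$ subject to
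$$\sum_{\tau\ni\omega}w_\tau\le\nu(\omega)\qquad(\omega\in\Omega).$$
Let $\Omega_0$ be the set of $\omega$ for which this inequality is strict. By maximality, $\Omega_0$ contains no bad set. By the Helly property, the sets $\bigcap\mathcal F(\omega)$ with $\omega\in\Omega_0$ have a common point. So $\nu(\Omega_0)<1/2$, and $hW\ge\nu(\Omega\setminus\Omega_0)>1/2$.

Draw $\tau_1,\dots,\tau_m$ independently with probabilities $w_\tau/W$. Then $\Pr(\omega\in\tau_i)\le2h\nu(\omega)$. By Theorem 5 and the Helly property, there is always an obstructed tuple whose entries come from $\tau_i$'s with $h$ distinct indices.

An independent uniformly random map $\pi:[m]\to[h]$ is bijective on these $h$ indices with probability $h!/h^h\ge e^{-h}$. Being obstructed does not depend on the order of the entries. So, by averaging, there is a fixed $\pi$ for which the sets $U_j=\bigcup_{\pi(i)=j}\tau_i$ satisfy (a).

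A union bound gives $e^{-h}\le(2hm)^h\,\nu^h(\text{obstructed})$. Since $2ehm\le e^{3r}$, (b) follows. ∎

For a sequence $y_1,\dots,y_n$ and $A\subseteq[n]$, write $y_A=\{y_i:i\in A\}$.

**Lemma 7 (padding).** Let $s\ge4h$, and let $y_1,\dots,y_n$ be an $n$-sample from $\mu$. Let $A_1,\dots,A_h$ be disjoint random subsets of $[n]$, independent of $y$, with each $|A_j|$ binomial of mean $s/2$. Consider a property of $h$-tuples of sets that is preserved when the sets shrink. Its probability for $h$ independent $s$-samples is at most twice its probability for $(y_{A_1},\dots,y_{A_h})$.

*Proof.* By Chebyshev's inequality, all $|A_j|$ are at most $s$ with probability at least $1-2h/s\ge1/2$. Condition on this event, and extend each subsequence $(y_i)_{i\in A_j}$ to length $s$ with fresh points from $\mu$. This produces $h$ independent $s$-samples containing the sets $y_{A_j}$. ∎

## 4. A Gaussian minimax inequality

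Let $g,g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^n$. We use Gaussian concentration [6, Theorems 5.5 and 5.6]. For a function $f$ that is $1$-Lipschitz in the Euclidean norm,
$$\mathbb Ee^{\lambda(f(g)-\mathbb Ef(g))}\le e^{\lambda^2/2}\qquad(\lambda\in\mathbb R).$$
So a one-sided deviation of at least $a\ge0$ from the mean has probability at most $e^{-a^2/2}$. In particular,
$$\Pr(f(g)\le t)\ge e^{-a^2/2}\quad\Longrightarrow\quad\mathbb Ef(g)\le t+a.\tag{1}$$
Applying (1) and then the upper tail bound to $f=\operatorname{dist}(\cdot,S)$ gives
$$\Pr(g\in S)\ge e^{-a^2/2}\quad\Longrightarrow\quad\Pr(\operatorname{dist}(g,S)<2a)\ge1-e^{-a^2/2}.\tag{2}$$

Call $F:X\times\mathbb R^n\to\mathbb R$ *admissible* if:

- each function $F(x,\cdot)$ is $1$-Lipschitz;
- only finitely many distinct functions $F(x,\cdot)$ occur;
- each level set $L_t(u)=\{x:F(x,u)\ge t\}$ is convex.

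**Theorem 8.** For every $n$ and every admissible $F$,
$$\mathbb E\max_xF(x,g)\le\max_x\mathbb EF(x,g)+24h\sqrt r .$$

So a point chosen before seeing $g$ is almost as good as one chosen afterwards, with a loss independent of $n$. We first compare with a point that must serve $h$ independent vectors at once.

**Lemma 9.** For admissible $F$,
$$\mathbb E\max_x\min_{j\le h}F(x,g_j)\le\max_x\mathbb EF(x,g)+11\sqrt r .$$

*Proof.* Put
$$t=\max_x\mathbb EF(x,g)+2,\qquad a=\sqrt{10r},\qquad\eta=e^{-a^2/2}=e^{-5r}.$$
Every $x$ lies in $L_t(g)$ with probability at most $e^{-2}<1/2$. Let $\Omega$ be the finite set of values of $L_t(\cdot)$, let $\nu$ be the law of $L_t(g)$, and let $\mathcal F(K)=\{K\}$. Take $U_1,\dots,U_h$ from Lemma 6(a), independently of $g_1,\dots,g_h$.

We replace the $U_j$ by Gaussian level sets, one at a time. For $0\le j\le h$, let $E_j$ be the event that there are $K_i\in U_i$ $(i>j)$ with
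$$\bigcap_{i\le j}L_{t+2a}(g_i)\cap\bigcap_{i>j}K_i=\varnothing .$$
Then $\Pr(E_0)\ge e^{-h}$.

Fix $j\ge1$ and condition on $g_1,\dots,g_{j-1},U_{j+1},\dots,U_h$. Let $\mathcal S$ be the set of $K\in\Omega$ for which there are $K_i\in U_i$ $(i>j)$ with
$$\bigcap_{i<j}L_{t+2a}(g_i)\cap K\cap\bigcap_{i>j}K_i=\varnothing .$$
The set $\mathcal S$ is now fixed, and $E_{j-1}$ is the event that $U_j$ meets $\mathcal S$. There are two cases.

- If $\nu(\mathcal S)<\eta$, then $E_{j-1}$ has conditional probability at most $2hm\eta\le e^{-2r}$.
- If $\nu(\mathcal S)\ge\eta$, then by (2), with conditional probability at least $1-\eta$ there is a $u$ with $\|u-g_j\|<2a$ and $L_t(u)\in\mathcal S$. The Lipschitz condition then gives $L_{t+2a}(g_j)\subseteq L_t(u)$, so $E_j$ holds.

In both cases the conditional probability of $E_j$ is at least that of $E_{j-1}$ minus $e^{-2r}$. Therefore
$$\Pr(E_h)\ge e^{-h}-he^{-2r}\ge\tfrac12e^{-r}\ge\eta .$$
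The function $G(u_1,\dots,u_h)=\max_x\min_jF(x,u_j)$ is $1$-Lipschitz on $\mathbb R^{nh}$, and $G(g_1,\dots,g_h)<t+2a$ on $E_h$. By (1), its mean is at most $t+3a$. Finally, $2+3\sqrt{10r}\le11\sqrt r$ for $r\ge2$. ∎

*Proof of Theorem 8.* For $0\le\rho\le1$ define
$$\phi_\rho(c)=\max_x\mathbb EF(x,c+\rho g),\qquad V(\rho)=\mathbb E\,\phi_\rho(c)\quad\text{with }c\sim N(0,(1-\rho^2)I).$$
Then $V(1)=\max_x\mathbb EF(x,g)$ and $V(0)=\mathbb E\max_xF(x,g)$. By the Lipschitz condition, $V$ is continuous. Put $\kappa=\sqrt{1-1/h}$. We show that
$$V(\kappa\rho)\le V(\rho)+12\rho\sqrt r\qquad(0<\rho\le1).\tag{3}$$

For fixed $c$, the function $F(x,c+\rho u)/\rho$ is admissible. Apply Lemma 9 to it and average over an independent $c\sim N(0,(1-\rho^2)I)$. This gives
$$\mathbb E\max_x\min_jF(x,c+\rho g_j)\le V(\rho)+11\rho\sqrt r.\tag{4}$$

To bound the left side from below, we recenter the $h$ vectors at their mean. Put $\bar g=\frac1h\sum_{j\le h}g_j$ and $c'=c+\rho\bar g$, so that
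$$c+\rho g_j=c'+\rho(g_j-\bar g).$$
Here $c'\sim N(0,(1-\kappa^2\rho^2)I)$. The tuple $(g_j-\bar g)_{j\le h}$ is independent of $c'$, and each of its entries has law $N(0,\kappa^2I)$.

Condition on $c'$ and choose $x$ attaining $\phi_{\kappa\rho}(c')$. Each variable
$$Y_j=\phi_{\kappa\rho}(c')-F(x,c+\rho g_j)$$
has conditional mean $0$ and satisfies $\mathbb Ee^{\lambda Y_j}\le e^{\lambda^2\rho^2/2}$. Bounding $e^{\lambda\max_jY_j}$ by $\sum_je^{\lambda Y_j}$ and optimizing $\lambda$ gives
$$\mathbb E\max_jY_j\le\rho\sqrt{2\ln h}\le\rho\sqrt r .$$
So the left side of (4) is at least $V(\kappa\rho)-\rho\sqrt r$. This proves (3).

Summing (3) over $\rho=1,\kappa,\kappa^2,\dots$ gives
$$V(0)-V(1)\le\frac{12\sqrt r}{1-\kappa}\le24h\sqrt r .\qquad\blacksquare$$

## 5. Arbitrary convexity spaces

*Proof of Theorem 2.* Let $s=\lceil Ch^3r\ln h\rceil$ for a large absolute constant $C$. Put $n=2hs$ and $p=1/(4h)$, so that $pn=s/2$.

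Let $\xi$ be a standard normal variable with density $\varphi$, and define $\theta$ by $\Pr(\xi\ge\theta)=p$. Then $1\le\theta\le\sqrt{6\ln h}$. The standard bounds
$$\frac{\varphi(t)}{2t}\le\Pr(\xi\ge t)\le\frac{\varphi(t)}t\qquad(t\ge1)$$
give
$$\Pr(\xi\ge\theta+1/\theta)\ge\frac{e^{-3/2}\varphi(\theta)}{4\theta}\ge\frac p{20}.\tag{5}$$

**Step 1: an admissible function.** Fix $y_1,\dots,y_n\in X$. For $v\in\mathbb R^n$ let $A(v)=\{i:v_i\ge\theta\}$, and define
$$F(x,u)=\operatorname{dist}\bigl(u,\ \{v:x\notin\operatorname{conv}y_{A(v)}\}\bigr).$$
The set in braces is nonempty because $\operatorname{conv}\varnothing=\varnothing$. It takes only finitely many values as $x$ varies. Moreover,
$$L_t(u)=\bigcap_{\|v-u\|<t}\operatorname{conv}y_{A(v)}$$
is convex. So $F$ is admissible.

**Step 2: a good point for each $u$.** Let $B=B(u)=\{i:u_i\ge\theta+1/\theta\}$, and suppose $B\neq\varnothing$. Consider the sets $B'\subseteq B$ with $|B\setminus B'|<|B|/h$. Any $h$ of them share an index. By the Helly property, some point $x$ lies in $\operatorname{conv}y_{B'}$ for all of them.

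If $x\notin\operatorname{conv}y_{A(v)}$, it follows that $|B\setminus A(v)|\ge|B|/h$. Each $i\in B\setminus A(v)$ has $u_i-v_i>1/\theta$. Hence, for every $u$,
$$\max_xF(x,u)\ge\frac1\theta\sqrt{|B(u)|/h}.$$
By (5), $|B(g)|$ is binomial with mean at least $s/40$. By Chebyshev's inequality, it is at least $s/80$ with probability at least $1/2$. So, for $C$ large enough,
$$\mathbb E\max_xF(x,g)\ge\frac12\sqrt{\frac{s}{480\,h\ln h}}\ge28h\sqrt r .$$

**Step 3: one point for almost all $u$.** By Theorem 8 there is a point $x$, depending only on $y_1,\dots,y_n$, with $\mathbb EF(x,g)\ge4h\sqrt r$. By concentration,
$$\Pr\bigl(x\notin\operatorname{conv}y_{A(g)}\bigr)\le\Pr(F(x,g)=0)\le e^{-8h^2r}.\tag{6}$$

**Step 4: arbitrary measures.** Let $\mu$ be finitely supported, and let $y_1,\dots,y_n$ be an $n$-sample from it. Independently for each index $i$, put $i$ into one of $A_1,\dots,A_h$, each with probability $p$, or into none of them.

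Each $A_j$ has the law of $A(g)$. Applying (6) conditionally on $y$, the hulls $\operatorname{conv}y_{A_j}$ fail to have a common point with probability at most $he^{-8h^2r}$. By Lemma 7, the hulls of $h$ independent $s$-samples fail to have a common point with probability at most
$$2he^{-8h^2r}<e^{-3hr}.$$

Now consider Lemma 6 with $\nu=\mu^s$ and $\mathcal F(\omega)=\{\operatorname{conv}\omega\}$. Conclusion (b) is false, so the hypothesis is false. That is, some point lies in the hull of an $s$-sample with probability at least $1/2$. This is $\mathrm{Sel}(s)$, and Lemma 4 finishes the proof. ∎

## 6. The optimal bound under $S_3$

On any sequence of points, halfspaces have VC-dimension less than $r$, because $r$ shattered points would have no Radon partition (see [17] or [8, §8.2]).

We use the following standard consequence of Dudley's entropy integral and the covering number bound for VC classes [5, Corollary 2.2.8 and Theorem 2.6.4]. If a nonempty family $\mathcal G\subseteq2^{[n]}$ has VC-dimension at most $r$, and $\epsilon_1,\dots,\epsilon_n$ are independent uniform signs, then
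$$\mathbb E\max_{G\in\mathcal G}\sum_{i\in G}\epsilon_ib_i\le C_0\sqrt r\,\|b\|_2\qquad(b\in\mathbb R^n),\tag{7}$$
where $C_0$ is absolute.

We also need a case of the disambiguation theorem of Alon, Hanneke, Holzman and Moran [2]. We include their short proof.

**Lemma 10.** For any $y_1,\dots,y_n\in X$ with $n\ge2$, there is a family $\mathcal D\subseteq2^{[n]}$ of size $\exp(O(r\log^2n))$ with the following property. For any disjoint convex sets $K_0,K_1$, some $D\in\mathcal D$ contains every $i$ with $y_i\in K_1$ and no $i$ with $y_i\in K_0$.

*Proof.* Each pair $(K_0,K_1)$ defines a partial labeling of $[n]$, giving $i$ the label $b$ when $y_i\in K_b$. A class $\mathcal A$ of partial labelings *shatters* $S$ if every labeling in $\{0,1\}^S$ is the restriction of a member of $\mathcal A$. Let $\operatorname{sh}(\mathcal A)$ be the number of shattered sets. The class of all our labelings shatters no $r$ indices, so it has $\operatorname{sh}\le n^r$.

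Let $\mathcal A_{i,b}$ be the subclass giving $i$ the label $b$. Then
$$\operatorname{sh}(\mathcal A_{i,0})+\operatorname{sh}(\mathcal A_{i,1})\le\operatorname{sh}(\mathcal A).$$
Indeed, neither subclass shatters a set containing $i$, and if both shatter $S$, then $\mathcal A$ shatters both $S$ and $S\cup\{i\}$.

Given a target labeling, start with the full class $\mathcal A$ and scan $i=1,\dots,n$. Guess the label $b$ maximizing $\operatorname{sh}(\mathcal A_{i,b})$, taking $0$ in a tie. If the target gives $i$ the label $1-b$, record $i$, output $1-b$, and replace $\mathcal A$ by $\mathcal A_{i,1-b}$. Otherwise output $b$.

The output extends the target and is determined by the set of recorded indices. Each recorded index at least halves $\operatorname{sh}(\mathcal A)$, which stays positive because $\mathcal A$ contains the target. So at most $r\log_2n$ indices are recorded, and there are at most $(n+1)^{r\log_2n}$ outputs. ∎

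*Proof of Theorem 3.* We use Section 3 with $h=r$. Fix an integer constant $\Lambda\ge48(C_0^2+5)$, and put
$$n=\Lambda r^3,\qquad s=2\Lambda r^2.$$
Since $r$ is only an upper bound on the Radon number, we may assume that $r$ exceeds a sufficiently large absolute constant.

Let $\mu$ have finite support $P$, and let
$$\mathcal H=\{\operatorname{conv}(H\cap P):H\text{ a halfspace}\}.$$
This is a finite family of convex sets with the same traces on $P$ as the halfspaces. For an $s$-sample $\omega$, let $\mathcal F(\omega)$ consist of the members of $\mathcal H$ containing $\omega$. By $S_3$,
$$\bigcap\mathcal F(\omega)=\operatorname{conv}\omega.$$
By Lemma 6(b), it suffices to show that $r$ independent $s$-samples are obstructed with probability less than $e^{-3r^2}$. Since $4e^{-4r^2}<e^{-3r^2}$, Lemma 7 reduces this to the following claim.

**Claim.** Fix $y_1,\dots,y_n\in P$, and let $\chi:[n]\to[r]$ be uniformly random. Say that a tuple $\mathbf H=(H_1,\dots,H_r)\in\mathcal H^r$ *fits* if $y_i\in H_{\chi(i)}$ for all $i$. Then the probability that some tuple with empty intersection fits is at most $2e^{-4r^2}$.

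Put $M_i(\mathbf H)=\{a\in[r]:y_i\notin H_a\}$. A tuple fits exactly when $\chi(i)\notin M_i(\mathbf H)$ for all $i$. Let $w=\lfloor\frac14\log_2r\rfloor$. Call a tuple with empty intersection *light* if $|M_i(\mathbf H)|\le w$ for at least $3n/4$ indices $i$, and *heavy* otherwise.

**Heavy tuples.** These can be counted directly, as in [3, 15]. By the Sauer–Shelah lemma there are at most $n^{r^2}$ patterns $(M_i)_{i\le n}$. A heavy pattern fits with probability at most $\exp(-wn/(4r))$. For large $r$ we have $\ln n\le4\ln r$ and $w\ge\frac14\ln r$. Since $\Lambda\ge240$, some heavy tuple fits with probability at most
$$\exp\bigl(r^2(\ln n-\Lambda w/4)\bigr)\le e^{-4r^2}.$$

**Light tuples fall into few classes.** There is a family $\mathcal I$ of $O(\sqrt r\log^2r)$ subsets of $[r]$ with this property: for any disjoint $M,M'\subseteq[r]$ of size at most $w$, some $I\in\mathcal I$ contains $M$ and avoids $M'$. Indeed, there are at most $(r+1)^{2w}$ such pairs, and a random $I$ serves a given pair with probability at least $4^{-w}\ge r^{-1/2}$.

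For a light tuple $\mathbf H$ and $I\in\mathcal I$, the convex sets $\bigcap_{a\in I}H_a$ and $\bigcap_{a\notin I}H_a$ are disjoint. By Lemma 10 we can choose $D_I\in\mathcal D$ such that
$$M_i(\mathbf H)\subseteq I\ \Rightarrow\ i\in D_I,\qquad M_i(\mathbf H)\cap I=\varnothing\ \Rightarrow\ i\notin D_I.\tag{8}$$
Classify light tuples by the list $(D_I)_{I\in\mathcal I}$. This classification does not depend on $\chi$. For large $r$, the number of classes is at most
$$\exp\bigl(O(r^{3/2}\log^4r)\bigr)\le e^{r^2}.$$

Let $\mathbf H,\mathbf H'$ be in the same class, possibly equal. For at least $n/2$ indices $i$, both $M_i(\mathbf H)$ and $M_i(\mathbf H')$ have size at most $w$. For each such $i$ these two sets intersect. Otherwise some $I\in\mathcal I$ would contain one and avoid the other, contradicting (8).

Let $v(\mathbf H)\in\{0,1\}^{[n]\times[r]}$ have entries $v_{ia}=\mathbf 1[y_i\notin H_a]$. We have shown that, within a class,
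$$\langle v(\mathbf H),v(\mathbf H')\rangle\ge n/2.\tag{9}$$

**Each class is unlikely to contain a fitting tuple.** Fix a class. Let $z$ be the point of smallest norm in the Euclidean convex hull of its vectors $v(\mathbf H)$, and put $Q=\|z\|^2$. The entries of $z$ lie in $[0,1]$. By (9), $Q\ge n/2$. By minimality of the norm, $\langle z,v(\mathbf H)\rangle\ge Q$ throughout the class.

For any $\mathbf H\in\mathcal H^r$ define
$$Z(\mathbf H)=\sum_iz_{i,\chi(i)}\mathbf 1[y_i\notin H_{\chi(i)}],$$
and put
$$\Delta=\max_{\mathbf H\in\mathcal H^r}\bigl(\mathbb EZ(\mathbf H)-Z(\mathbf H)\bigr).$$
A tuple in the class has $\mathbb EZ(\mathbf H)=\langle z,v(\mathbf H)\rangle/r\ge Q/r$, while a fitting tuple has $Z(\mathbf H)=0$. So if a member of the class fits, then $\Delta\ge Q/r$.

Set $\lambda=1/12$. The usual symmetrization with an independent copy of $\chi$ gives $\mathbb Ee^{\lambda\Delta}\le\mathbb Ee^{2\lambda R}$, where
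$$R=\max_{\mathbf H\in\mathcal H^r}\sum_i\epsilon_iz_{i,\chi(i)}\mathbf 1[y_i\notin H_{\chi(i)}].$$
Condition on $\chi$, and put $\sigma_a^2=\sum_{i:\chi(i)=a}z_{ia}^2$ and $\sigma^2=\sum_a\sigma_a^2$. The maximum defining $R$ splits into a sum over the $r$ colors. So (7) and the Cauchy–Schwarz inequality give
$$\mathbb E_\epsilon R\le C_0\sqrt r\sum_a\sigma_a\le C_0r\sigma .$$
Changing $\epsilon_i$ changes $R$ by at most $2z_{i,\chi(i)}$. The bounded differences inequality in exponential-moment form [6, §6.1] therefore gives
$$\mathbb E_\epsilon e^{2\lambda R}\le\exp(2\lambda C_0r\sigma+2\lambda^2\sigma^2)\le\exp(C_0^2r^2+3\lambda^2\sigma^2).$$
Now average over $\chi$. Using $e^t\le1+2t$ on $[0,1]$,
$$\mathbb Ee^{3\lambda^2\sigma^2}=\prod_i\frac1r\sum_ae^{3\lambda^2z_{ia}^2}\le\exp(6\lambda^2Q/r).$$
By Markov's inequality and $Q\ge\Lambda r^3/2$,
$$\Pr(\Delta\ge Q/r)\le\exp\Bigl(C_0^2r^2-\frac Q{24r}\Bigr)\le\exp\Bigl(\bigl(C_0^2-\tfrac\Lambda{48}\bigr)r^2\Bigr)\le e^{-5r^2}.$$

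Summing over the at most $e^{r^2}$ classes, some light tuple fits with probability at most $e^{-4r^2}$. Together with the heavy case, this proves the Claim. Hence $\mathrm{Sel}(s)$ holds, and Lemma 4 finishes the proof. ∎

## 7. What remains open

Let $T(r)$ be the supremum of $r_k/k$ over all $k$ and all convexity spaces with Radon number at most $r$. We have proved
$$\Omega(r^2)\le T(r)\le O(r^4\log r),$$
and that the lower bound is the correct order under $S_3$. We have not determined the order without a separation axiom. In particular, does $r_k=O(hrk)$ hold in every convexity space? By Theorem 1, this would be best possible.
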